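# Non-Preemptive Throughput Maximization Is APX-Hard

Claude

*Autonomous unpublished manuscript*

**Abstract.** In Throughput Maximization, each job has a processing time, a release time and a deadline, and the goal is to schedule as many jobs as possible without preemption. The best known approximation ratio is $12/11+\varepsilon$. Whether the problem has a polynomial-time approximation scheme (PTAS) has remained open.

We prove that it has none unless P = NP. There is a constant $\delta>0$ such that, on one machine, it is NP-hard to distinguish instances in which all jobs can be scheduled from instances in which every schedule omits a $\delta$ fraction of them. This holds for unweighted jobs, unary input and nearly equal processing times. It extends to every fixed number of machines.

The main ingredient is a new structured PCP theorem: gap 3SAT remains NP-hard when the variable–clause incidences form a constant number of order-preserving matchings.

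## 1. Introduction

An instance of *Throughput Maximization* consists of $n$ jobs. Job $j$ has an integer processing time $p_j>0$ and a window $[r_j,d_j)$ with integer endpoints. A schedule on $m$ identical machines selects some jobs. It gives each selected job a machine and an interval $[s_j,s_j+p_j)\subseteq[r_j,d_j)$ with $s_j$ an integer. Intervals on the same machine must be disjoint. The goal is to maximize the number of selected jobs.

### 1.1 Previous results

The problem is strongly NP-hard on one machine [GJ77]. The approximation ratio has improved as follows.

| Authors | Ratio |
|---|---|
| Spieksma [Spi99] | $2$ |
| Chuzhoy, Ostrovsky, Rabani [COR06] | $e/(e-1)+\varepsilon$ |
| Im, Li, Moseley [ILM20] | $1.551+\varepsilon$ |
| Armbruster, Grandoni, Tinguely, Wiese [AGTW26] | $4/3+\varepsilon$; pseudo-polynomial $5/4+\varepsilon$ |
| Tong, Xu [TX26] | $17/13+\varepsilon$; pseudo-polynomial $21/17+\varepsilon$ |
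| Cherniavskii, Koshelev, Kupavskii, Moiseev, Ozhegov, Shekhovtsov [CKK+26] | $12/11+\varepsilon$ |

Several special cases and relaxations can be solved optimally or almost optimally.

- Equal processing times on one machine can be handled exactly in polynomial time [CDJ+06].
- There is a PTAS when both the number of machines and the number of distinct processing times are fixed [HRS20].
- There is a quasi-polynomial approximation scheme if the machines may run at speed $1+\varepsilon$ [ILMT15].
- On $m$ machines one can obtain a $1-O(\sqrt{(\log m)/m})-\varepsilon$ fraction of the optimum [ILM20].

Spieksma [Spi99] excluded a PTAS for a different problem, in which each job has an arbitrary list of allowed intervals. For jobs with a single window, no constant-factor hardness was known. The question of a PTAS versus APX-hardness is stated as open in [AGTW26] and [TX26].

### 1.2 New results

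**Theorem 1.** There is an absolute constant $\delta>0$ such that, for every fixed $m\ge1$ and $\eta>0$, it is NP-hard to distinguish between the following two kinds of $n$-job instances on $m$ machines:

- all $n$ jobs can be scheduled;
- every schedule omits at least $\delta n/m$ jobs.

This holds even if all numbers are written in unary and $\max_j p_j\le(1+\eta)\min_j p_j$.

Thus there is no approximation scheme running in polynomial or pseudo-polynomial time unless P = NP. A randomized scheme would imply NP = RP. A quasi-polynomial scheme would put NP in quasi-polynomial time, so the extra speed in [ILMT15] cannot be removed unless that happens. Section 6 shows that the problem is also APX-complete in the formal sense. Our $\delta$ is very small, and we do not estimate it.

Theorem 1 rests on a structured PCP theorem. Let $X$ and $Y$ be linearly ordered sets. A *monotone matching* in $X\times Y$ is the graph of a strictly increasing partial function. A relation is *$D$-monotone* if it can be partitioned into at most $D$ monotone matchings. Whenever we construct such a relation, we also construct the partition.

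An *occurrence* of a CNF formula is a pair $(x,C)$ such that the variable $x$ appears in the clause $C$.

**Theorem 2.** There are constants $D$ and $\delta_2>0$ and a polynomial-time reduction from SAT to CNF formulas, with linearly ordered variables and linearly ordered clauses, that has the following properties.

1. Each clause has two or three literals, on distinct variables. Each variable occurs exactly twice positively and once negatively.
2. The set of occurrences is $D$-monotone.
3. Satisfiable instances give satisfiable formulas.
4. Unsatisfiable instances give formulas in which every assignment falsifies at least a $\delta_2$ fraction of the clauses.

### 1.3 Overview

A reduction would like to use a job as a wire between gadgets at the two ends of its window. But the job can also run in any sufficiently long slot in between. The algorithms of [AGTW26, TX26, CKK+26] exploit this freedom.

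The freedom disappears within a family of nested windows in which the outer jobs are longer. One such family gives only a planar wiring. However, a counting argument shows that a constant number of families, with separate ranges of processing times, barely interfere with one another. A nested family corresponds to a monotone matching, so Theorem 2 implies Theorem 1 (Section 3).

Routing an arbitrary PCP through monotone matchings takes logarithmically many layers, which destroys a constant gap. We therefore build a PCP with the required structure directly.

Its random seed lies in a product of constantly many cyclic groups. Each query consists of some coordinates of the seed, each shifted by a function of the earlier coordinates. A cyclic shift preserves order except where it wraps around. This lets us use monotone expanders to enforce consistency between seeds that make the same query (Section 4). The PCP itself is constructed in Section 5.

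We use several known ideas.

- Proof composition and low-degree encodings come from [AS98, ALM+98]. The test that a polynomial vanishes on a grid is from [BS08].
- Traversing a subfield grid by multiplication in an extension field is from Shaltiel and Umans [SU05].
- Our last inner verifier is a cyclic analogue of a long code test [BGS98, Hås01].
- Enforcing consistency by expanders is due to Papadimitriou and Yannakakis [PY91]. Dvir and Wigderson [DW10] observed that a graph product of this kind can preserve monotonicity.
- Letting each literal choose between its variable and its clause follows the hardness proof for graph balancing [EKS14].

## 2. Two cited theorems

We order $\mathbb Z_n$ as $0<1<\dots<n-1$.

**Theorem A** (monotone expanders; Bourgain [Bou09], Bourgain and Yehudayoff [BY13]). There are constants $d_0$ and $c_0\in(0,1]$ with the following property. For every $n$ one can construct, in time polynomial in $n$, a $d_0$-monotone relation $X_n\subseteq\mathbb Z_n\times\mathbb Z_n$. For every $S\subseteq\mathbb Z_n$, at least $c_0\min(|S|,n-|S|)$ pairs of $X_n$ have exactly one entry in $S$.

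We recall why this holds for every $n$. The construction in [BY13] is a fixed finite family of increasing Möbius maps $\psi$ with rational coefficients, from subintervals of $[0,1]$ to $[0,1]$. It satisfies $|\bigcup_\psi\psi(A)|\ge(1+c_0)|A|$ for every measurable $A$ with $|A|\le1/2$.

Cut $[0,1]$ into $n$ equal cells $I_a$, and take all pairs $(a,b)$ for which some $\psi(I_a)\cap I_b$ has positive length. Expansion follows by taking $A$ to be a union of cells. For a fixed $\psi$, the pairs form a chain in the product order. Each $a$ and each $b$ appears in at most $C=O(1)$ of them, because $\psi$ is bi-Lipschitz. Taking every $C$-th pair splits the chain into $C$ monotone matchings.

The *distance* between two functions on a finite set is the fraction of points at which they differ. The degree of a polynomial means its total degree.

**Theorem B** (low-degree test; Friedl and Sudan [FS95, Theorem 7]). There is a constant $c_1$ such that the following holds for every finite field $F$ with $|F|\ge c_1d$. Let $f:F^\nu\to F$. For $a,y\in F^\nu$, let $P_{a,y}$ be a univariate polynomial of degree at most $d$. Suppose that
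$$\Pr_{a,y\in F^\nu,\ \lambda\in F}\big[P_{a,y}(\lambda)\ne f(a+\lambda y)\big]\le\beta\le\tfrac1{10}.$$
Then $f$ is within distance $2\beta$ of a polynomial of degree at most $d$.

We need the standard vector-valued version.

**Corollary B′.** Suppose also that $|F|\ge4d$. Then Theorem B holds for maps $f:F^\nu\to F^t$ and $t$-tuples of polynomials, with $4\beta$ in place of $2\beta$.

*Proof.* For each $v\in F^t$, Theorem B gives a polynomial $p_v$ within distance $2\beta$ of $\langle v,f\rangle$. For $\alpha\in F$, the polynomials $p_{\alpha v+v'}$ and $\alpha p_v+p_{v'}$ agree on at least a $1-6\beta>d/|F|$ fraction of the points. By the Schwartz–Zippel lemma they are equal.

Hence $p_v=\langle v,p\rangle$ for a single tuple $p$ of polynomials of degree at most $d$. If $f(x)\ne p(x)$, then $\langle v,f(x)\rangle\ne p_v(x)$ for at least half of all $v$. Averaging over $v$ gives the bound. ∎

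## 3. From formulas to schedules

In this section we deduce Theorem 1 from Theorem 2.

### 3.1 The construction

Take a formula from Theorem 2, with variables $x_1<\dots<x_N$ and clauses $C_1<\dots<C_M$. It has $3N\le3M$ occurrences. The *class* $c(o)\in\{1,\dots,D\}$ of an occurrence $o$ is the index of the monotone matching that contains it.

Number the occurrences $\rho(o)=1,\dots,3N$, first by class and then in increasing order within each class. Assume $\eta\le1$, and put
$$L=\lceil(12N+2)/\eta\rceil,\qquad p_o=L+4\rho(o).$$
Then $L<p_o-2$ and $p_o+1<2L$.

There is one *gadget* for each variable and each clause. The gadgets occupy consecutive time intervals, starting at time $0$, in the order
$$x_N,\ x_{N-1},\ \dots,\ x_1,\ C_1,\ C_2,\ \dots,\ C_M .$$

**Walls.** Consider a gadget that starts at time $S$. Let $o_1,\dots,o_t$ be the occurrences of its variable or clause. For a variable we have $t=3$, and we let $o_2$ be the negative occurrence.

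Put $\ell_i=p_{o_i}$, except that $\ell_2=p_{o_2}-1$ in a variable gadget. Define
$$a_0=S-1,\qquad a_i=a_{i-1}+L+\ell_i\quad(1\le i\le t).$$
The gadget occupies $[S,a_t+L)$. It contains $t+1$ jobs $W_0,\dots,W_t$ of length $L$, called *walls*. Their windows are:

- $[a_0+1,\ a_0+1+L)$ for $W_0$;
- $[a_i,\ a_i+L+1)$ for $W_i$ with $0<i<t$;
- $[a_t,\ a_t+L)$ for $W_t$.

The windows of all walls are pairwise disjoint.

If all walls are scheduled, then $W_i$ starts at $a_i+e_i$, where $e_0=1$, $e_t=0$, and each other $e_i$ can be chosen freely in $\{0,1\}$. The interval between $W_{i-1}$ and $W_i$ is a *slot of $o_i$*. Its length is
$$\ell_i+e_i-e_{i-1}\in[\,p_{o_i}-2,\ p_{o_i}+1\,].\tag{1}$$
The slot is *wide* if its length is at least $p_{o_i}$, and *narrow* otherwise. Each occurrence has two slots, one at its variable and one at its clause.

The gadgets behave as follows.

**(V)** In a variable gadget, slot 1 is wide iff $e_1=1$, slot 3 is wide iff $e_2=0$, and slot 2 is wide iff $(e_1,e_2)=(0,1)$. So we can make both positive slots wide, or make the negative slot wide. A positive slot and the negative slot are never wide together.

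**(C)** In a clause gadget, the differences $e_i-e_{i-1}$ sum to $-1$, so some slot is narrow. For any $i^*$, we can make all slots other than slot $i^*$ wide by setting $e_i=1$ for $i<i^*$ and $e_i=0$ for $i\ge i^*$.

**Tokens and fillers.** Each occurrence $o=(x,C)$ has two further jobs: a *token* of length $p_o$ and a *filler* of length $p_o-2$. Their common window runs from the start of the gadget of $x$ to the end of the gadget of $C$.

There are $7N+M$ walls, so the number of jobs is $n=13N+M\le14M$. All processing times lie in $[L,(1+\eta)L]$. All windows lie in $[0,2Ln)$, so all numbers are polynomially bounded.

### 3.2 Analysis

**Lemma 3.** If the formula is satisfiable, then all jobs can be scheduled on one machine.

*Proof.* Fix a satisfying assignment and choose one true literal in each clause. By (V), make the variable slots of all true literals wide. By (C), make the clause slots of all unchosen literals wide.

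Every occurrence now has a wide slot. Put its token there. Put its filler in its other slot, where it fits by (1). ∎

**Lemma 4.** From a one-machine schedule that omits $z$ jobs, one can compute an assignment that falsifies at most $2Dz$ clauses.

*Proof.* **Step 1: restore the walls.** Insert each omitted wall anywhere in its window, and delete the jobs that overlap it. These jobs are not walls. There are at most two of them, since every job has length at least $L$. The new schedule contains all walls and omits $y\le2z$ jobs.

Every scheduled token or filler now lies inside a slot. Each slot is shorter than $2L$, so it holds at most one job. There are $6N$ slots and $6N$ tokens and fillers. Hence exactly $y$ slots are empty.

**Step 2: a displaced job moves to a higher class.** Call a job of occurrence $o$ *displaced* if it lies in a slot of some $o'\ne o$. We claim that then $c(o')>c(o)$.

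By (1), $p_o-2\le p_{o'}+1$. Since $o\ne o'$, this gives $\rho(o)<\rho(o')$, and so $c(o)\le c(o')$.

Suppose the classes are equal. Write $o=(x,C)$ and $o'=(x',C')$. By monotonicity, $x<x'$ and $C<C'$. The gadget of $x'$ then lies to the left of the job's window, and the gadget of $C'$ lies to its right. So the job cannot use either slot of $o'$. This proves the claim.

**Step 3: few jobs are displaced.** Give each slot, token and filler the class of its occurrence. Each occurrence has two slots and two jobs, so the classes of the slots and of these jobs have the same sum. By Step 2, the number of displaced jobs is at most
$$\sum_{j\text{ in a slot}}\big(c(\text{slot of }j)-c(j)\big)=\sum_{j\text{ omitted}}c(j)-\sum_{\sigma\text{ empty slot}}c(\sigma)\le(D-1)y.$$
So at most $Dy\le2Dz$ tokens are omitted or displaced.

**Step 4: read off an assignment.** Set a variable to false iff its negative slot is wide. By (V), every literal whose variable slot is wide is true.

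By (C), each clause has an occurrence $o$ whose clause slot is narrow. If the token of $o$ is neither omitted nor displaced, it lies in the variable slot of $o$. That slot is then wide, so the clause is satisfied. Distinct clauses give distinct tokens, and the bound follows. ∎

**Proof of Theorem 1.** Put $\delta'=\delta_2/(28D)$. On one machine, a satisfiable SAT instance gives a complete schedule by Lemma 3. For an unsatisfiable instance, Lemma 4 shows that every schedule omits at least $\delta_2M/(2D)\ge\delta'n$ jobs.

For $m$ machines, cut $[0,2Ln)$ into $2n$ *tiles* of length $L$. For each tile, add $m-1$ jobs of length $L$ whose window is that tile. The total number of jobs is now $n_m\le2mn$. In the satisfiable case, the new jobs fill $m-1$ machines and the original jobs use the last one.

In the unsatisfiable case, take a schedule that omits $z$ jobs. Suppose a tile has $i\ge1$ of its jobs omitted. Then only $i+1$ machines are available to original jobs during that tile. So at most $2(i+1)\le4i$ scheduled original jobs meet the tile.

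Delete these original jobs, for every such tile. The remaining original jobs run only while $m-1$ tile jobs are running, so they are pairwise disjoint in time. They form a one-machine schedule that omits at most $4z$ original jobs. Therefore
$$z\ge\delta'n/4\ge\delta'n_m/(8m).$$
Take $\delta=\delta'/8$. ∎

## 4. From triangular verifiers to formulas

### 4.1 Triangular verifiers

A *box of rank $r$* is a set $\Omega=\mathbb Z_{n_1}\times\dots\times\mathbb Z_{n_r}$, ordered lexicographically. For $S\subseteq\{1,\dots,r\}$, write $\Omega_S=\prod_{j\in S}\mathbb Z_{n_j}$.

A map $\varphi:\Omega\to\Omega_S$ is *triangular with support $S$* if
$$\varphi(\omega)=\big(\omega_j+h_j(\omega_1,\dots,\omega_{j-1})\big)_{j\in S},$$
where each $h_j$ is an arbitrary function with values in $\mathbb Z_{n_j}$.

A *triangular verifier* with $k$ tables and *complexity* $s$ consists of:

- a box $\Omega$ of *seeds*;
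- triangular query maps $\varphi_1,\dots,\varphi_k$, with supports $S_1,\dots,S_k$;
- for each $\omega\in\Omega$, a Boolean circuit $P_\omega$ with at most $s$ gates of fan-in at most two, whose input is $k$ strings of $s$ bits.

A *proof* is a tuple of tables $f_i:\Omega_{S_i}\to\{0,1\}^s$. The verifier draws $\omega$ uniformly and accepts iff
$$P_\omega\big(f_1(\varphi_1(\omega)),\dots,f_k(\varphi_k(\omega))\big)=1.$$
Thus each table is queried exactly once.

Verifiers are represented explicitly, by listing the queries and the circuit for each seed. When table entries belong to some other finite set, we represent them by bit strings through a fixed surjection that ignores unused bits.

**Theorem 5.** There is a constant $\delta_1>0$ and a polynomial-time reduction from SAT to triangular verifiers of rank $18$, with $12$ tables and constant complexity, such that:

- for a satisfiable instance, some proof is always accepted;
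- for an unsatisfiable instance, every proof is rejected with probability at least $\delta_1$.

We prove Theorem 5 in Section 5. First we deduce Theorem 2 from it.

### 4.2 Monotone consistency checks

**Lemma 6.** Let $\varphi$ be a triangular map on a box $\Omega$ of constant rank $r$. In time polynomial in $|\Omega|$ one can construct an $(r2^rd_0)$-monotone relation $R\subseteq\Omega\times\Omega$ with the following properties.

1. If $(\omega,\omega')\in R$, then $\varphi(\omega)=\varphi(\omega')$.
2. Let $a$ be any labelling of $\Omega$, and let $f(\alpha)$ be a most frequent label on the fiber $\varphi^{-1}(\alpha)$. Then
$$\#\{\omega:a(\omega)\ne f(\varphi(\omega))\}\le\frac2{c_0}\,\#\{(\omega,\omega')\in R:a(\omega)\ne a(\omega')\}.$$

*Proof.* Let $S$ be the support of $\varphi$, and call the coordinates outside $S$ *free*. Given any value of $\varphi(\omega)$ and any values of the free coordinates, we can solve uniquely for $\omega$ from left to right. So the free coordinates identify each fiber with $\prod_{i\notin S}\mathbb Z_{n_i}$.

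For each free $i$, let $R_i$ consist of the pairs $(\omega,\omega')$ that lie in the same fiber, satisfy $(\omega_i,\omega_i')\in X_{n_i}$, and agree in all other free coordinates. Put $R=\bigcup_iR_i$. Property 1 holds by definition.

*Monotonicity.* Fix $i$ and one of the $d_0$ monotone matchings $\mu$ of $X_{n_i}$. The corresponding pairs of $R_i$ form a partial map $\omega\mapsto\omega'$, given by
$$\omega'_j=\begin{cases}\mu(\omega_i)&j=i,\\ \omega_j&j\notin S,\ j\ne i,\\ (\omega_j+\Delta_j)\bmod n_j&j\in S.\end{cases}$$
Here $\Delta_j\in\{0,\dots,n_j-1\}$ represents $h_j(\omega_1,\dots,\omega_{j-1})-h_j(\omega'_1,\dots,\omega'_{j-1})$. By induction on $j$, the shift $\Delta_j$ depends only on $\omega_1,\dots,\omega_{j-1}$, and $\omega'_j$ depends only on $\omega_1,\dots,\omega_j$.

Split the domain of this map into at most $2^r$ parts, according to the set of $j\in S$ for which $\omega_j+\Delta_j\ge n_j$.

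Let $\omega<\xi$ lie in the same part, and let $j$ be the first coordinate where they differ. Their images agree before coordinate $j$. If $j$ is free, then $\omega'_j<\xi'_j$, because $\mu$ and the identity are increasing. If $j\in S$, the two points have the same shift $\Delta_j$, and either both wrap around or neither does. So again $\omega'_j<\xi'_j$.

Hence the map is strictly increasing on each part. In total, $R$ is covered by at most $r2^rd_0$ monotone matchings.

*Property 2.* First consider a labelling of $\mathbb Z_n$ with label classes $A_1,A_2,\dots$. Suppose that $b$ pairs of $X_n$ have unequal labels. By Theorem A, two independent uniform points have different labels with probability
$$\sum_l\frac{|A_l|}n\Big(1-\frac{|A_l|}n\Big)\le\sum_l\frac{\min(|A_l|,n-|A_l|)}n\le\frac{2b}{c_0n}.\tag{2}$$

Now fix a fiber $\Gamma$. Let $b_i$ be the number of pairs of $R_i$ in $\Gamma$ with unequal labels. No such pair belongs to two different $R_i$.

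Draw $\omega,\xi\in\Gamma$ independently and uniformly, and change $\omega$ into $\xi$ one free coordinate at a time. The step for coordinate $i$ compares two independent uniform points on a uniformly random line in direction $i$. There are $|\Gamma|/n_i$ such lines. By (2), the label changes in this step with probability at most $2b_i/(c_0|\Gamma|)$. Hence
$$\Pr[a(\omega)\ne a(\xi)]\le\frac{2\sum_ib_i}{c_0|\Gamma|}.$$
So for some $\xi$, at most $(2/c_0)\sum_ib_i$ points of $\Gamma$ have a label other than $a(\xi)$. The same bound holds for a most frequent label. Summing over the fibers proves the claim. ∎

### 4.3 Proof of Theorem 2

Take the verifier of Theorem 5. Let $R^{(i)}$ be the relation that Lemma 6 gives for $\varphi_i$.

**Constraints.** For each seed $\omega$, introduce Boolean variables for $k=12$ strings $a_1(\omega),\dots,a_k(\omega)$ of constant length. Impose two kinds of constraints:

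- $P_\omega(a_1(\omega),\dots,a_k(\omega))=1$, for each $\omega$;
- $a_i(\omega)=a_i(\omega')$, for each $i$ and each $(\omega,\omega')\in R^{(i)}$.

If a proof $(f_i)$ is always accepted, then $a_i=f_i\circ\varphi_i$ satisfies all constraints.

Conversely, suppose an assignment violates $v$ constraints. By Lemma 6, the tables of most frequent labels are rejected on at most $2v/c_0$ seeds. So for an unsatisfiable SAT instance,
$$v\ge c_0\delta_1|\Omega|/2.\tag{3}$$

Call $\omega$ the *home* of the variables and constraints introduced above for $\omega$. In particular, the equality constraint for $(\omega,\omega')$ has home $\omega$. Each seed is home to $O(1)$ variables and constraints. Each constraint involves $O(1)$ variables, and each variable is in $O(1)$ constraints.

**Normal form.** Apply the following standard steps; the third is from [Tov84].

1. Replace each constraint by $O(1)$ clauses, each on three distinct variables, using private auxiliary variables. The clauses can all be satisfied iff the constraint holds. The new clauses and variables inherit the home of the constraint.
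2. List every clause twice and delete unused variables. Each variable now occurs between $2$ and $O(1)$ times.
3. Replace a variable with $t$ occurrences by $t$ copies $y_1,\dots,y_t$, one for each occurrence. Add the clauses $\neg y_l\vee y_{l+1}$, with indices modulo $t$. The copies and these cycle clauses inherit the home of the variable.
4. Each variable now occurs exactly three times, and with both signs. Negate variables where needed, so that each occurs twice positively.

These steps preserve satisfiability and give property 1. The formula has $O(|\Omega|)$ clauses.

Suppose an assignment falsifies $z$ clauses. Give each old variable the value of its first copy. A clause from step 2 is then false only if its new version is false, or one of its variables has a false cycle clause. So $O(z)$ of the original constraints are violated. By (3), $z$ is at least a constant times $|\Omega|$ in the unsatisfiable case. This gives property 4.

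**Monotonicity.** Order the variables by their homes, breaking ties arbitrarily, and order the clauses in the same way. Within each home, number the variables and the clauses by indices in $\{1,\dots,\kappa\}$, where $\kappa=O(1)$.

For each occurrence $(x,C)$, the pair $(\mathrm{home}(C),\mathrm{home}(x))$ lies in the identity relation or in some $R^{(i)}$. So it lies in one of $O(1)$ fixed monotone matchings on $\Omega$. Classify $(x,C)$ by one such matching, the index of $x$, and the index of $C$.

Two distinct occurrences in the same class give distinct pairs of the same matching. Their variables and their clauses are therefore strictly ordered in the same direction. So each of the $O(1)$ classes is a monotone matching. ∎

## 5. Constructing triangular verifiers

### 5.1 Composition

An *inner verifier for $(k,s)$* assigns a triangular verifier $\mathcal V_P$ to each circuit $P$ that has at most $s$ gates and $k$ inputs of $s$ bits.

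All the $\mathcal V_P$ have the same box $\Omega'$, the same number $k'\ge k$ of tables, the same supports, and the same complexity $s'$. The first $k$ query maps $\psi_1,\dots,\psi_k$ do not depend on $P$. The other query maps $\psi_i^P$ may depend on $P$.

For each $i\le k$, there must also be an encoder $\mathrm{Enc}_i$ from $\{0,1\}^s$ to possible $i$-th tables, and a decoder $\mathrm{Dec}_i$ in the other direction. Neither may depend on $P$. We require two properties, where $\gamma>0$ is called the *gap*.

- **Completeness.** If $P(a_1,\dots,a_k)=1$, then $\mathrm{Enc}_1(a_1),\dots,\mathrm{Enc}_k(a_k)$ extend to a proof that $\mathcal V_P$ always accepts.
- **Soundness.** If $\mathcal V_P$ rejects $(f_1,\dots,f_{k'})$ with probability less than $\gamma$, then $P(\mathrm{Dec}_1(f_1),\dots,\mathrm{Dec}_k(f_k))=1$.

**Lemma 7.** Let $\mathcal V$ be a triangular verifier on $\Omega$ with $k$ tables and complexity $s$. An inner verifier for $(k,s)$ yields a triangular verifier $\mathcal V^\circ$ on $\Omega\times\Omega'$, with $k'$ tables and complexity $s'$, such that:

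1. If $\mathcal V$ always accepts some proof, then so does $\mathcal V^\circ$.
2. A proof that $\mathcal V^\circ$ rejects with probability $\varepsilon$ decodes to a proof that $\mathcal V$ rejects with probability at most $\varepsilon/\gamma$.

*Proof.* On seed $(\omega,\omega')$, query table $i$ at
$$\big(\varphi_i(\omega),\psi_i(\omega')\big)\quad\text{if }i\le k,\qquad\big(\omega,\psi_i^{P_\omega}(\omega')\big)\quad\text{if }i>k.$$
Apply the circuit that $\mathcal V_{P_\omega}$ uses on seed $\omega'$. These query maps are triangular: their supports are fixed, and all coordinates of $\omega$ precede those of $\omega'$.

For item 1, let $(f_i)$ be always accepted. For $i\le k$, put $f_i^\circ(\alpha,\cdot)=\mathrm{Enc}_i(f_i(\alpha))$. For each $\omega$, completeness of $\mathcal V_{P_\omega}$ supplies the rows $f_i^\circ(\omega,\cdot)$ for $i>k$.

For item 2, put $f_i(\alpha)=\mathrm{Dec}_i(f_i^\circ(\alpha,\cdot))$. Suppose $\mathcal V$ rejects $(f_i)$ on seed $\omega$. By soundness, $\mathcal V^\circ$ rejects with probability at least $\gamma$ conditioned on $\omega$. ∎

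### 5.2 An algebraic inner verifier

**Lemma 8.** Fix $k$. For each $s\ge2$ there is an inner verifier for $(k,s)$ with rank $4$, $k+3$ tables, $\mathrm{poly}(s)$ seeds, complexity $\mathrm{poly}(\log s)$, and gap $1/100$. Each $\mathcal V_P$ can be constructed, and each decoder evaluated, in time $\mathrm{poly}(s)$.

*Proof.* The plan is to make every shift a multiplication in one finite field. The multiplicative group of that field is cyclic.

Put $w=(k+5)s$. By introducing a variable for each gate, convert $P$ into a CNF formula in variables $z_0,\dots,z_{w-2}$, some possibly unused. The first $ks$ variables are the input bits. An input extends to a satisfying assignment iff $P$ accepts it. Delete tautological clauses, and repeat clauses so that there are exactly $w$, numbered $0,\dots,w-1$.

**Fields.** Let $h$ be the least power of two that is at least $\max(h_0,\,2\log_2w+3)$, where $h_0$ is a large absolute constant. Let $\nu\ge3$ be the least odd integer with $h^\nu>w^2$. Then $\nu\le h$ and $h^\nu\le h^3w^2$. Put
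$$q=h^4,\qquad d=3\nu h\le3h^2.$$
We choose $h_0$ so that $q\ge\max(c_1,200)\,d$.

Let $E$ be the field with $q^\nu=\mathrm{poly}(s)$ elements. Let $H$, $F$ and $K$ be its subfields with $h$, $q$ and $h^\nu$ elements, respectively. Let $g$ generate $K^*$.

The minimal polynomial of $g$ over $H$ has degree $\nu$. It remains irreducible over $F$, because $[F:H]=4$ is coprime to $\nu$. Thus $1,g,\dots,g^{\nu-1}$ is a basis both of $K$ over $H$ and of $E$ over $F$.

Use this basis to identify $E$ with $F^\nu$ and $K$ with $H^\nu$. Multiplication by a fixed element of $E$ is then a linear map of $F^\nu$.

**Local equations.** For $0\le i,j<w$, call the point $g^{iw+j}\in H^\nu$ *cell $(i,j)$*. The cells are distinct. Multiplication by $g$ moves to the next column, and multiplication by $g^w$ moves to the next row. The *cells of input $l$* are the cells $(0,j)$ for which $z_j$ is a bit of the $l$-th input string.

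Let $N_{ij}(A)$ be $1-A$ if clause $i$ contains $z_j$, be $A$ if it contains $\neg z_j$, and be $1$ otherwise.

Consider a tuple $V=(I_1,\dots,I_k,A,B,A^+,B^+)$ of $F$-valued functions. At cell $(i,j)$, impose the following equations on their values:

1. $A^2=A$.
2. $A^+=A$, if $i<w-1$.
3. $B=1$ if $j=0$, and $B=0$ if $j=w-1$.
4. $B^+=B\cdot N_{ij}(A)$, if $j<w-1$.
5. $I_l=A$, if $(i,j)$ is a cell of input $l$.

We also impose the shift identities
$$A^+(x)=A(g^wx),\qquad B^+(x)=B(gx).\tag{4}$$

Suppose all of these hold. By equations 1 and 2, $A$ takes a constant value $z_j\in\{0,1\}$ on column $j$. By equations 3 and 4, $\prod_{j<w-1}N_{ij}(z_j)=0$ for every $i$. So every clause is satisfied. Equation 5 now gives:

$(*)$ The values of $I_1,\dots,I_k$ on the cells of their respective inputs are bits, and they form an input accepted by $P$.

At each $x\in H^\nu$, write equation $e\in\{1,\dots,5\}$ as the vanishing of a polynomial of degree at most two in $V$. Use the zero polynomial where nothing is imposed. Interpolate the coefficients over $H^\nu$. This gives a polynomial $\Phi_e(x,V)$ of degree at most $\nu h$ in $x$ and at most two in $V$.

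Let $Z(\tau)=\prod_{a\in H}(\tau-a)$. A polynomial $R$ vanishes on $H^\nu$ iff $R(x)=\sum_{\alpha=1}^\nu Z(x_\alpha)Q_\alpha(x)$ for some polynomials $Q_\alpha$ of degree at most $\deg R$. To see this, divide $R$ successively by the $Z(x_\alpha)$. The remainder has degree less than $h$ in each variable, so it is zero if it vanishes on $H^\nu$.

We will therefore test the identities
$$\Phi_e(x,V(x))=\sum_{\alpha=1}^\nu Z(x_\alpha)\,Q_{e,\alpha}(x)\qquad(e=1,\dots,5).\tag{5}$$

**The verifier.** Put $t=k+4+5\nu$. The tables are:

- $f_1,\dots,f_k:E^*\to F$;
- $U,U':E^*\to F^t$, with components named after the entries of $V$ and the $Q_{e,\alpha}$;
- $\Lambda$, which assigns a $t$-tuple of univariate polynomials over $F$ of degree at most $d$ to each $(u,y)\in(E\setminus F)\times E^*$.

The seed is
$$(\theta,u,\lambda,x)\in\{1,g,g^w\}\times(E\setminus F)\times F\times E^*.$$
Put $y=x/(u+\lambda)$, which is defined since $u\notin F$. The verifier reads $f_1(x),\dots,f_k(x)$, $U(x)$, $U'(\theta x)$ and $\Lambda(u,y)$. It accepts iff all of the following checks pass.

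- **(a)** The value of $\Lambda(u,y)$ at $\lambda$ is $U(x)$.
- **(b)** For each $l$, $f_l(x)$ is the $I_l$-component of $U(x)$.
- **(c)** The components of $U(x)$ satisfy (5) at $x$.
- **(d)** If $\theta=1$, then $U'(x)=U(x)$. If $\theta=g$, the $B$-component of $U'(gx)$ equals the $B^+$-component of $U(x)$. If $\theta=g^w$, the $A$-component of $U'(g^wx)$ equals the $A^+$-component of $U(x)$.

Identify the ranges of the first three seed coordinates with cyclic groups arbitrarily. Identify $E^*$ with $\mathbb Z_{|E|-1}$ by a discrete logarithm. The queries become
$$\log x,\qquad\log x+\log\theta,\qquad\big(u,\ \log x-\log(u+\lambda)\big).$$
All of them are triangular and independent of $P$.

The answers have $\mathrm{poly}(h)$ bits. For a fixed seed, we hard-wire $\theta$, $\lambda$, the values $Z(x_\alpha)$, and the coefficients of $\Phi_e(x,\cdot)$. The checks then need $\mathrm{poly}(h)=\mathrm{poly}(\log s)$ gates. Since $|E|=\mathrm{poly}(s)$, the fields, logarithms and interpolations can all be computed in time $\mathrm{poly}(s)$.

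**Encoding and decoding.** Take the polynomial of degree less than $h$ in each variable that equals the bits of $a$ on the cells of input $l$, and is zero elsewhere on $H^\nu$. Let $\mathrm{Enc}_l(a)$ be its restriction to $E^*$.

Distinct polynomials of degree at most $d$ agree on at most a $2d/q\le1/100$ fraction of $E^*$. So at most one of them is within distance $1/10$ of a given table $f$. If there is one, $\mathrm{Dec}_l(f)$ returns its values on the cells of input $l$, replacing non-bits by $0$. Otherwise it returns the zero string.

As a function on $E$, such a polynomial is a univariate polynomial of degree at most $dq^{\nu-1}\le|E|/200$. Reed–Solomon decoding therefore finds it in time $\mathrm{poly}(s)$.

**Completeness.** Extend an accepted input $(a_1,\dots,a_k)$ to a satisfying assignment $z$, and put $z_{w-1}=0$. Let $I_l$ be the polynomial that defines $\mathrm{Enc}_l(a_l)$.

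At cell $(i,j)$, put $A=z_j$ and $B=\prod_{j'<j}N_{ij'}(z_{j'})$. Set both to zero elsewhere on $H^\nu$, and interpolate. Define $A^+$ and $B^+$ by (4). All these polynomials have degree at most $\nu h$, since the substitutions in (4) are linear.

Each $\Phi_e(x,V(x))$ has degree at most $3\nu h=d$ and vanishes on $H^\nu$. So there are polynomials $Q_{e,\alpha}$ of degree at most $d$ that satisfy (5).

Let $U=U'$ be the resulting polynomial map. Let $\Lambda(u,y)$ be its restriction to the line $\tau\mapsto uy+\tau y$. Since $x=uy+\lambda y$, every check passes.

**Soundness.** Suppose the rejection probability is less than $0.01$.

The triple $(u,\lambda,y)$ is uniform on $(E\setminus F)\times F\times E^*$. Hence $(a,y)=(uy,y)$ is uniform among the pairs in $E^2$ with $y\ne0$ and $a\notin Fy$, and it is independent of $\lambda$. The other pairs make up at most a $2/q\le0.01$ fraction of $E^2$. Give them arbitrary line polynomials, and define $U(0)$ arbitrarily.

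By check (a), Corollary B′ applies with $\beta=0.02$. It gives a polynomial map $\widehat U$ of degree at most $d$ within distance $0.08$ of $U$ on $E$, and hence within $0.09$ on $E^*$.

Each of the three cases of check (d) fails for at most a $0.03$ fraction of $x\in E^*$. In particular, $U'$ is within distance $0.12$ of $\widehat U$. It follows that the components of $\widehat U$ satisfy:

- each identity in (4) on at least a $1-0.03-0.12-0.09=0.76$ fraction of $E^*$;
- each identity in (5) on at least a $1-0.01-0.09=0.9$ fraction of $E^*$.

These identities have degree at most $3d<q/2$, and each holds on more than half of $F^\nu$. By the Schwartz–Zippel lemma they hold everywhere. The right side of (5) vanishes on $H^\nu$, so $\widehat U$ satisfies all local equations, and $(*)$ applies to it.

Finally, by check (b), $f_l$ is within distance $0.1$ of the $I_l$-component of $\widehat U$. So the decoders return the accepted input given by $(*)$. ∎

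### 5.3 An inner verifier of constant complexity

**Lemma 9.** Fix $k$. For each $s$ there is an inner verifier for $(k,s)$ with rank $5$, $k+2$ tables, $2^{2^{O(s)}}$ seeds, complexity $O(1)$, and gap $\gamma=2^{-k}/72$. Construction and decoding take time polynomial in the number of seeds.

*Proof.* Assign the first $2^{ks}$ odd primes to the tuples $\sigma=(\sigma_1,\dots,\sigma_k)\in(\{0,1\}^s)^k$. Write $\pi_\sigma$ for the prime of $\sigma$, and put $Q=\prod_\sigma\pi_\sigma\le2^{2^{O(s)}}$.

For $y\in\{0,1\}^s$ and $b\in\{0,1\}^k$, define
$$\Pi(y,b)=\prod\big\{\pi_\sigma:\ P(\sigma)=1\text{ and }\langle\sigma_i,y\rangle=b_i\text{ for all }i\big\}.$$
Inner products are taken modulo two, and the empty product is $1$.

**The verifier.** The tables are $f_1,\dots,f_k:\{0,1\}^s\to\{0,1\}$ and two maps $G,G'$ from $\mathbb Z_Q$ to the three complex cube roots of unity. Write $f(y)=(f_1(y),\dots,f_k(y))$.

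The seed is
$$(\mu,y,b,v,z)\in\mathbb Z_3\times\{0,1\}^s\times\{0,1\}^k\times\mathbb Z_Q\times\mathbb Z_Q,$$
where the bit strings are read as elements of $\mathbb Z_{2^s}$ and $\mathbb Z_{2^k}$. The verifier reads $f(y)$, $G(z)$ and $G'(z+\Delta)$, and acts as follows.

| $\mu$ | $\Delta$ | Reject iff |
|---|---|---|
| $0$ | $0$ | $G(z)\ne G'(z+\Delta)$ |
| $1$ | $1$ | $G(z)=G'(z+\Delta)$ |
| $2$ | $v\,\Pi(y,b)$ | $f(y)=b$ and $G(z)\ne G'(z+\Delta)$ |

The shift $\Delta$ depends only on coordinates that precede $z$, so all queries are triangular. The first $k$ queries do not depend on $P$. For a fixed seed, the decision is a function of $k+4$ bits.

Let $\mathrm{Enc}_i(a)$ be the table $y\mapsto\langle a,y\rangle$. Let $\mathrm{Dec}_i$ return a string whose encoding is nearest to the given table. Distinct encodings have distance $1/2$.

**Completeness.** Let $P(\sigma)=1$. Properly colour the cycle $\mathbb Z_{\pi_\sigma}$ with three colours. Let $G(z)=G'(z)$ be the colour of $z\bmod\pi_\sigma$.

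The cases $\mu=0$ and $\mu=1$ never reject. If $\mu=2$ and $f(y)=b$, then $\pi_\sigma$ divides $\Delta$. So this case does not reject either.

**Soundness.** Suppose the rejection probability is $\varepsilon<\gamma$. Put $\Pi_y=\Pi(y,f(y))$.

The case $\mu=0$ shows that $G$ and $G'$ have distance at most $3\varepsilon$. The point $z+\Delta$ is always uniform, and $b=f(y)$ holds with probability $2^{-k}$ for each $y$. So the other two cases give
$$\Pr_z[G(z)=G(z+1)]\le6\varepsilon,\qquad\Pr_{y,v,z}[G(z)\ne G(z+v\Pi_y)]\le6\cdot2^k\varepsilon.\tag{6}$$

Let $\zeta$ be a primitive $Q$-th root of unity, and expand $G(z)=\sum_{a\in\mathbb Z_Q}\widehat G(a)\zeta^{az}$. Distinct cube roots of unity have squared distance $3$. So Parseval's identity gives, for every $\Delta$,
$$3\Pr_z[G(z)\ne G(z+\Delta)]=\sum_{a\ne0}|\widehat G(a)|^2\,|\zeta^{a\Delta}-1|^2.\tag{7}$$

Taking $\Delta=1$ and using (6), we get
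$$\sum_{a\ne0}|\widehat G(a)|^2\ge\tfrac34(1-6\varepsilon)\ge\tfrac12.$$

Now take $\Delta=v\Pi_y$. The average of $|\zeta^{av\Pi_y}-1|^2$ over $v$ is $0$ if $Q\mid a\Pi_y$, and $2$ otherwise. So (6) and (7) give
$$2\sum_{a\ne0}|\widehat G(a)|^2\,\Pr_y[Q\nmid a\Pi_y]\le18\cdot2^k\varepsilon<\tfrac14.$$
Hence some $a\ne0$ has $\Pr_y[Q\nmid a\Pi_y]<1/4$.

Since $a\ne0$ in $\mathbb Z_Q$, some prime $\pi_\sigma$ does not divide $a$. This prime must then divide $\Pi_y$ for more than $3/4$ of all $y$. By the definition of $\Pi_y$, we have $P(\sigma)=1$, and each $f_i$ has distance less than $1/4$ from $\mathrm{Enc}_i(\sigma_i)$. So $\mathrm{Dec}_i(f_i)=\sigma_i$ for all $i$. ∎

### 5.4 Proof of Theorem 5

Write the SAT instance as a circuit with $s_0$ input bits and at most $s_0$ gates, padding so that $s_0$ is large. View it as a triangular verifier on the box $\mathbb Z_1$, with one table that holds the entire assignment. If the instance is unsatisfiable, this verifier rejects every proof with probability $1$.

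Using Lemma 7, compose three times with the inner verifier of Lemma 8. The number of tables becomes $4$, $7$ and then $10$. The rank becomes $13$, and the number of seeds is $\mathrm{poly}(s_0)$. The complexity is now
$$s_3=\mathrm{poly}(\log\log\log s_0)=o(\log\log s_0).$$

Compose once more, with the inner verifier of Lemma 9. This multiplies the number of seeds by $2^{2^{O(s_3)}}=s_0^{o(1)}$. The resulting verifier has rank $18$, $12$ tables and constant complexity, and it is constructed in polynomial time.

By Lemma 7, a satisfiable instance has a proof that is always accepted. For an unsatisfiable instance, every proof is rejected with probability at least
$$\delta_1=100^{-3}\cdot2^{-10}/72.$$
This proves Theorem 5, and with it Theorems 2 and 1. ∎

## 6. Consequences

Theorem 1 already excludes a PTAS. Formal APX-completeness follows by the argument of Khanna, Motwani, Sudan and Vazirani [KMSV98].

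**Corollary 10.** For every fixed $m$, Throughput Maximization on $m$ machines is APX-complete under PTAS reductions.

*Proof.* Constant-factor approximations are known, so the problem is in APX.

Every decoding step in Sections 3–5 runs in polynomial time. Hence a schedule that omits less than a $\delta/m$ fraction of the jobs yields, in polynomial time, a satisfying assignment of the original SAT instance.

We reduce from Max-3SAT, which is APX-complete. Take an instance with $c$ clauses and an accuracy $\varepsilon\in(0,1)$. Put $J=\lfloor2/\varepsilon\rfloor+1$. For $0\le j<J$, express "some assignment satisfies at least $j\varepsilon c/2$ clauses" as a SAT instance. Reduce it to a scheduling instance with $n_j$ jobs.

Let $n^*=\max_jn_j$. For every $j$, take $\lceil n^*/n_j\rceil$ copies of the $j$-th instance, and place all copies in disjoint time ranges. There are at most $2Jn^*$ jobs in total.

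A schedule of value at least $(1-\delta/(4Jm))\,\mathrm{OPT}$ falls short of the optimum by at most $\delta n^*/(2m)$. So for each attainable threshold $j$, some copy of the $j$-th instance omits less than a $\delta/m$ fraction of its jobs.

Decode all copies and keep the best assignment. It is within $\varepsilon c/2$ of the Max-3SAT optimum. That optimum is at least $c/2$, so the assignment achieves at least a $1-\varepsilon$ fraction of it. ∎

Theorem 2 also has consequences outside scheduling. A graph has *queue number* at most $t$ if its vertices can be ordered, and its edges split into $t$ classes, so that no two edges in a class are strictly nested.

**Corollary 11.** Assume P ≠ NP. There is a class of graphs of maximum degree four and bounded queue number on which Maximum Independent Set has no PTAS. There is a class of bounded twin-width on which it has no polynomial-time constant-factor approximation.

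*Proof.* Take a formula from Theorem 2. Form a graph $G$ on its occurrences. Join two occurrences if they share a clause, or if they are opposite literals of one variable. The maximum degree is at most four. The independence number $\alpha(G)$ equals the maximum number of simultaneously satisfiable clauses.

Order the occurrences by their clauses. For any two classes, the adjacent pairs that share a clause form a monotone matching. So do the adjacent pairs that share a variable. Hence $G$ has queue number at most $2D^2$, which proves the first claim.

For the second claim we use the self-improvement argument of [BGK+21b]. Bounded queue number implies bounded twin-width [BGK+21a], and lexicographic powers do not increase twin-width [BGK+21b]. The $t$-th lexicographic power of $G$ has independence number $\alpha(G)^t$. A sufficiently large constant $t$ therefore gives any desired constant gap. ∎

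The exact approximation threshold of Throughput Maximization remains open. On one machine it now lies between $1+\delta$ and $12/11$. On $m$ machines, the fraction of the optimum that must be lost is at least $\delta/m$ by Theorem 1, and at most $O(\sqrt{(\log m)/m})$ by [ILM20].

## References

- [AGTW26] A. Armbruster, F. Grandoni, A. Tinguely, A. Wiese. Improved approximation algorithms for non-preemptive throughput maximization. STOC 2026. arXiv:2603.29451.
- [ALM+98] S. Arora, C. Lund, R. Motwani, M. Sudan, M. Szegedy. Proof verification and the hardness of approximation problems. *J. ACM* 45, 1998.
- [AS98] S. Arora, S. Safra. Probabilistic checking of proofs: a new characterization of NP. *J. ACM* 45, 1998.
- [BGK+21a] É. Bonnet, C. Geniet, E. J. Kim, S. Thomassé, R. Watrigant. Twin-width II: small classes. SODA 2021.
- [BGK+21b] É. Bonnet, C. Geniet, E. J. Kim, S. Thomassé, R. Watrigant. Twin-width III: Max Independent Set, Min Dominating Set, and Coloring. ICALP 2021.
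- [BGS98] M. Bellare, O. Goldreich, M. Sudan. Free bits, PCPs, and nonapproximability: towards tight results. *SIAM J. Comput.* 27, 1998.
- [Bou09] J. Bourgain. Expanders and dimensional expansion. *C. R. Math.* 347, 2009.
- [BS08] E. Ben-Sasson, M. Sudan. Short PCPs with polylog query complexity. *SIAM J. Comput.* 38, 2008.
- [BY13] J. Bourgain, A. Yehudayoff. Expansion in $\mathrm{SL}_2(\mathbb R)$ and monotone expanders. *Geom. Funct. Anal.* 23, 2013. Conference version: Monotone expansion, STOC 2012.
- [CDJ+06] M. Chrobak, C. Dürr, W. Jawor, Ł. Kowalik, M. Kurowski. A note on scheduling equal-length jobs to maximize throughput. *J. Scheduling* 9, 2006.
- [CKK+26] M. Cherniavskii, M. Koshelev, A. Kupavskii, S. Moiseev, F. Ozhegov, A. Shekhovtsov. A $(12/11+\varepsilon)$-approximation for nonpreemptive throughput maximization. arXiv:2611.24201, 2026.
- [COR06] J. Chuzhoy, R. Ostrovsky, Y. Rabani. Approximation algorithms for the job interval selection problem and related scheduling problems. *Math. Oper. Res.* 31, 2006.
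- [DW10] Z. Dvir, A. Wigderson. Monotone expanders: constructions and applications. *Theory of Computing* 6, 2010.
- [EKS14] T. Ebenlendr, M. Krčál, J. Sgall. Graph balancing: a special case of scheduling unrelated parallel machines. *Algorithmica* 68, 2014.
- [FS95] K. Friedl, M. Sudan. Some improvements to total degree tests. ISTCS 1995. arXiv:1307.3975.
- [GJ77] M. R. Garey, D. S. Johnson. Two-processor scheduling with start-times and deadlines. *SIAM J. Comput.* 6, 1977.
- [Hås01] J. Håstad. Some optimal inapproximability results. *J. ACM* 48, 2001.
- [HRS20] D. Hyatt-Denesik, M. Rahgoshay, M. R. Salavatipour. Approximations for throughput maximization. ISAAC 2020. arXiv:2001.10037.
- [ILM20] S. Im, S. Li, B. Moseley. Breaking $1-1/e$ barrier for nonpreemptive throughput maximization. *SIAM J. Discrete Math.* 34, 2020.
- [ILMT15] S. Im, S. Li, B. Moseley, E. Torng. A dynamic programming framework for non-preemptive scheduling problems on multiple machines. SODA 2015.
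- [KMSV98] S. Khanna, R. Motwani, M. Sudan, U. Vazirani. On syntactic versus computational views of approximability. *SIAM J. Comput.* 28, 1998.
- [PY91] C. H. Papadimitriou, M. Yannakakis. Optimization, approximation, and complexity classes. *J. Comput. Syst. Sci.* 43, 1991.
- [Spi99] F. C. R. Spieksma. On the approximability of an interval scheduling problem. *J. Scheduling* 2, 1999.
- [SU05] R. Shaltiel, C. Umans. Simple extractors for all min-entropies and a new pseudorandom generator. *J. ACM* 52, 2005.
- [Tov84] C. A. Tovey. A simplified NP-complete satisfiability problem. *Discrete Appl. Math.* 8, 1984.
- [TX26] W. Tong, Y. Xu. Coordinating boundaries: improved approximation algorithms for unweighted non-preemptive throughput maximization. arXiv:2610.34656, 2026.
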